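\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb Z} \nc{\Q}{\mathbb Q} \nc{\R}{\mathbb R} \nc{\C}{\mathbb C}
\nc{\F}{\mathbb F} \nc{\BB}{\mathbb B} \nc{\I}{\mathbb I} \nc{\E}{\mathcal E}
\nc{\U}{\mathbf U} \nc{\Ui}{\mathbf U^\imath} \nc{\Ud}{\dot{\mathbf U}^\imath}
\nc{\Bi}{\mathbf B^\imath} \nc{\Bd}{\dot{\mathbf B}^\imath}
\nc{\fg}{\mathfrak g} \nc{\fh}{\mathfrak h} \nc{\fk}{\mathfrak k}
\nc{\fl}{\mathfrak l} \nc{\fm}{\mathfrak m} \nc{\ft}{\mathfrak t} \nc{\fa}{\mathfrak a}
\nc{\la}{\lambda} \nc{\La}{\Lambda} \nc{\al}{\alpha} \nc{\ve}{\varepsilon}
\nc{\ii}{\mathrm i} \nc{\inv}{^{-1}} \nc{\uM}{\underline M}
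\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Res}{Res} \DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\title[Isotypic filtrations and $\imath$-canonical bases]{Isotypic filtrations and $\imath$-canonical bases of arbitrary finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37; Secondary 17B10, 34M40}

\begin{document}

\begin{abstract}
For every quantum symmetric pair of finite type, we show that the $\imath$-canonical basis of a tensor product of simple modules is compatible with an explicit filtration by isotypic components for the coideal subalgebra. We prove that the homomorphisms between the layers of this filtration do not depend on $q$. We deduce a refined Peter-Weyl theorem for the modified $\imath$quantum group.
\end{abstract}

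\maketitle

\section{Introduction}

\subsection{}
Lusztig \cite{L94} and Kashiwara \cite{K93} proved that canonical bases are compatible with isotypic filtrations. Let $\U$ be a quantum group of finite type and $M$ a tensor product of finite-dimensional simple $\U$-modules. The sum of the simple submodules of $M$ of highest weight $\ge\la$ is spanned by a part of the canonical basis. Each layer of this filtration is a direct sum of copies of a simple module with its own canonical basis. This leads to the refined Peter-Weyl theorem for the modified quantum group. In type A it corresponds under Schur duality to the theory of Kazhdan-Lusztig cells.

Now let $(\U,\Ui)$ be a quantum symmetric pair \cite{Le99,Ko14}, which quantizes a symmetric pair $(G,K)$. Bao and Wang \cite{BW18a,BW18b} constructed $\imath$-canonical bases of $M$ and of the modified form $\Ud$. In type AIII, Bao, Wang and Watanabe \cite{BWW18} let a parameter of $\Ui$ vary, and so obtained the canonical bases of the Hecke algebras of type B with unequal parameters.

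One would like to know how the $\imath$-canonical basis is related to the decomposition of $M$ over $\Ui$. The arguments for $\U$ use the triangular decomposition and $\mathfrak{sl}_2$-strings, which are not available for $\Ui$. Watanabe developed global crystal bases for one of the two families in \cite{BWW18} with asymptotic parameter \cite{Wa18}, and based module structures on simple modules in type AI \cite{Wa21}. In general type he obtained an unrefined Peter-Weyl decomposition \cite{Wa24}. Here we answer the question for all Satake diagrams of finite type, with or without black nodes.

\subsection{}
The parameters of $\Ui$ are encoded by a central element $\chi$ of $\fk=\operatorname{Lie}K$, which plays the role of the weight function in \cite{BWW18}. The simple $\Ui$-submodules $L^\imath(\nu)$ of $M$ are labeled by highest weights $\nu$ of $K$. Let $\nu^+$ be the dominant element for $G$ which is conjugate to
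\[
\nu+\rho_\fk+\chi .
\]

Our first main result (Theorem~\ref{thm:filt}) is that, for every $\gamma$, the sum of the submodules $L^\imath(\nu)\subset M$ with $\nu^+\ge\gamma$ is spanned by a part of the $\imath$-canonical basis. The modules with a given $\nu^+$ form a finite family. In general the basis does not separate the members of a family (Proposition~\ref{prop:sharp}).

The second main result (Theorem~\ref{thm:rigid}) describes the layers. Written in the $\imath$-canonical bases, the $\Ui$-homomorphisms between two layers are spanned by matrices independent of $q$. It follows that a layer is the direct sum of its cell modules, and that each $L^\imath(\nu)$ has a canonical lattice. These lattices filter all tensor products of Weyl modules, at every complex specialization of $q$.

As an application we prove the refined Peter-Weyl theorem for $\Ud$ (Theorem~\ref{thm:PW}). In particular, the two-sided cells of $\Ud$ are finite, and the analogue of the property P15 of \cite{L03} holds. We do not classify the cells inside a layer.

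\subsection{}
The proofs are analytic. Put $q=e^{-\pi\ii h}$. We realize $M$ as the solution space of a cyclotomic Knizhnik-Zamolodchikov (KZ) system with an irregular singularity. The integrality of an $\imath$-canonical basis element gives holomorphy and exponential growth for $\operatorname{Re}h\ge0$. Almost orthonormality and bar invariance give boundedness on the imaginary axis. The filtration of solutions by their exponents at the origin is described by functions with the same properties. By Carlson's theorem $q$ is transcendental over such functions, which forces the filtration to be independent of $q$.

Black nodes cause the main difficulty. They force the irregular type to be singular, and we then control the solutions only after projecting to highest weight vectors for the black Levi subalgebra. We recover the whole module by adding one more point to the system.

Several ingredients come from earlier work. The dynamical KZ system is from \cite{FMTV00}. The construction of $\U$ from its asymptotic solutions, including the degeneration to Levi subalgebras, is due for formal $h$ to Toledano Laredo \cite{TL16} and Toledano Laredo-Xu \cite{TX22}. Xu treated complex $h$ in type A and related it to crystals \cite{X20b,X21}, and he showed that cyclotomic Stokes matrices solve the reflection equation \cite{X20a}. The formal comparison of the cyclotomic KZ system with $\Ui$ is due to De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY23}. We need explicit versions with estimates in $h$, so we include proofs.

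Section~\ref{sec:QSP} fixes the setting and Section~\ref{sec:ODE} collects the analytic tools. In Sections~\ref{sec:U} and \ref{sec:Ui} we realize $\U$ and $\Ui$ by Stokes matrices. The main results are proved in Sections~\ref{sec:main} and \ref{sec:PW}.

\section{Quantum symmetric pairs with parameters}\label{sec:QSP}

In this section, we fix our conventions, which follow \cite{L94,BW18b}.

\subsection{The symmetric pair $(G,K)$}
Let $G$ be a simply connected semisimple complex group, with Lie algebra $\fg$, Cartan subalgebra $\fh$, simple roots $\al_i$, fundamental weights $\varpi_i$ and Chevalley generators $e_i,f_i$ $(i\in\I)$. We identify $\fh^*$ with $\fh$ by the invariant form for which $d_i=(\al_i,\al_i)/2$ is $1$ on short roots. The simple module $V(\la)$ has a real structure and an inner product such that $e_i,f_i$ are real and $e_i^*=f_i$. Let $x_\la$ be a real highest weight vector of norm $1$. We write $C_{\mathfrak s}$ and $\Omega_{\mathfrak s}$ for the Casimir element and tensor of a reductive subalgebra $\mathfrak s$, so that $\Delta C_{\mathfrak s}=C_{\mathfrak s}\otimes1+1\otimes C_{\mathfrak s}+2\Omega_{\mathfrak s}$. Put $\Omega=\Omega_\fg$.

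Let $(\I=\I_\bullet\sqcup\I_\circ,\tau)$ be a Satake diagram. Let $\fg_\bullet,w_\bullet,\rho_\bullet,\rho_\bullet^\vee$ be the usual objects attached to $\I_\bullet$. Let $n_\bullet\in G$ be the specialization at $q=1$ of Lusztig's operator $T_{w_\bullet}=T''_{w_\bullet,1}$. Choose signs $\epsilon_i$ such that
\[
\epsilon_j=-1\ \ (j\in\I_\bullet),\qquad
\epsilon_i\epsilon_{\tau i}=(-1)^{(2\rho^\vee_\bullet,\al_i)},\qquad
\epsilon_i=1\ \text{ if } w_\bullet\al_{\tau i}=\al_i .
\]
Let $\omega'$ be the automorphism $e_i\mapsto\epsilon_if_{\tau i}$, $f_i\mapsto\epsilon_ie_{\tau i}$. Then $\theta=\Ad(n_\bullet)\omega'$ is an involution which fixes $\fg_\bullet$ pointwise and acts on $\fh$ by $-w_\bullet\tau$. The group $K=G^\theta$ is connected and reductive.

Write $\fh=\ft\oplus\fa$ for the $\pm1$-eigenspaces of $\theta$, and accordingly $\mu=\mu_\ft+\mu_\fa$. Put $\fm=\fg_\bullet+\ft$. The Lie algebra $\fk$ is generated by $\fm$ and the $f_i+\theta f_i$.

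Fix a central element $\chi\in\fk$ such that a positive integer multiple of $(\chi,\cdot)$ is the differential of a character of $K$. It is self-adjoint. It is also real, since $(\chi,\cdot)$ is real on the above generators. Indeed, $(\chi,f_i+\theta f_i)=0$ for weight reasons unless $\theta\al_i=-\al_i$, and then $\theta f_i=e_i$.

Choose a Cartan subalgebra $\ft_K$ and positive roots for $\fk$. Let $\widehat K$ be the set of dominant weights of $K$, and $V_K(\nu)$ the simple module of highest weight $\nu$. Put $\hat\nu=\nu+\rho_\fk+\chi\in\ft_K$, and let $\nu^+\in\fh$ be the dominant $G$-conjugate of $\hat\nu$. Set
\[
\Gamma=\{\nu^+\mid\nu\in\widehat K\},\qquad
\gamma\le\gamma'\iff\gamma'-\gamma\in\textstyle\sum_i\Q_{\ge0}\al_i .
\]
If $\gamma<\gamma'$ then $|\gamma|<|\gamma'|$. Hence only finitely many $\nu$ satisfy $\nu^+\le\gamma$.

\subsection{The quantum symmetric pair $(\U,\Ui)$}
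Let $v$ be an indeterminate and $q=v^d$, where the positive integer $d$ is sufficiently divisible. Put $q_i=q^{d_i}$, $\delta_i=q_i-q_i\inv$ and $[s]_i=(q_i^s-q_i^{-s})/\delta_i$. Let $\U$ be the quantum group over $\C(v)$. The operator $K_\mu$ acts on weight $\la$ by $q^{(\mu,\la)}$, and $K_i=K_{\al_i}$. We use
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=1\otimes F_i+F_i\otimes K_i\inv .
\]
Let $\psi$ be the bar involution, and $\Theta=1-\sum_i\delta_iF_i\otimes E_i+\cdots$ the quasi-$R$-matrix. Let $\wp$ be the anti-involution with $\wp(F_i)=q_i\inv E_iK_i\inv$ and $\wp(K_\mu)=K_\mu$.

The subalgebra $\Ui$ is generated by $E_j,F_j$ $(j\in\I_\bullet)$, the $K_\mu\in\U$ with $\mu\in\ft$, and
\[
B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\tau i})K_i\inv+\kappa_iK_i\inv\qquad(i\in\I_\circ),
\]
where
\begin{equation}\label{eq:par}
\varsigma_i=\epsilon_i\,q^{\frac12(\al_i,\,\theta\al_i-2\rho_\bullet)-2(\chi,\al_i)},\qquad
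\kappa_i=[(\chi,e_i+f_i)]_i .
\end{equation}
If $\fk$ is semisimple then $\chi=0$, and these are the standard parameters. For an irreducible Hermitian pair, $\chi$ amounts to one rational number. In quasi-split type AIII it corresponds to $\log p/\log q$ in \cite{BWW18}, up to a change of conventions.

The intertwiner $\Upsilon$ lies in a completion of $\U^+$ and has constant term $1$. It commutes with $E_j,F_j,K_\mu\in\Ui$ and satisfies $B_i\Upsilon=\Upsilon\psi(B_i)$; see \cite{BW18a,BK19}.

\emph{We assume that $\Upsilon$ is integral over $\mathcal A=\Z[v,v\inv]$.} This is the condition under which $\imath$-canonical bases are defined. It holds for every Satake diagram when the parameters lie in $\Z[q,q\inv]$, by \cite[Theorem~D]{BW18b}. It holds for every $\chi$ in quasi-split type AIII, by \cite{BWW18}.

\subsection{The $\imath$-canonical bases}
Let $L(\la)$ be the simple $\U$-module of highest weight $\la$. Let $\eta_\la$ and $\xi_\la$ be its canonical basis elements of highest and lowest weight. By a \emph{tensor module} we mean
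\[
M=L(\la_1)\otimes\cdots\otimes L(\la_n),\quad\text{with classical limit}\quad
\uM=V(\la_1)\otimes\cdots\otimes V(\la_n).
\]
It has a bar involution $\psi$, defined using $\Theta$, and we put $\psi_\imath=\Upsilon\psi$. The $\imath$-canonical basis $\Bi(M)$ consists of the $\psi_\imath$-invariant elements which are congruent to a tensor product of canonical basis elements, modulo the $v\inv\Z[v\inv]$-span of such products \cite[Theorem~E]{BW18b}.

The product of the $\wp$-contravariant forms satisfies $(b,b')\in\delta_{b,b'}+v\inv\Z[v\inv]$ for $b,b'\in\Bi(M)$. We extend it to a Hermitian form, treating $v$ as real, and let $\{b^*\}$ be the dual basis. The sign $\equiv$ denotes equality of coordinates at $v=\infty$. Thus $b^*\equiv b$, and every self-adjoint idempotent is regular at $v=\infty$.

On $M\otimes L(\La)$ the involution $\psi_\imath=\Delta(\Upsilon)\Theta(\psi\otimes\psi)$ equals $\psi_\imath\otimes\psi$, up to terms which raise the weight of the second factor. So the $\imath$-canonical basis consists of elements $b\diamond b'\equiv b\otimes b'$, with $b\in\Bi(M)$ and $b'$ canonical, which differ from $b\otimes b'$ only by such terms. In particular,
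\begin{equation}\label{eq:ext}
b\diamond\eta_\La=b\otimes\eta_\La,\qquad (b\diamond\xi_\La)^*=b^*\otimes\xi_\La .
\end{equation}

\section{Differential equations with a parameter}\label{sec:ODE}

In this section, we study how solutions of linear differential equations depend on a parameter $h$. All coefficient matrices are real symmetric for real values of the variables.

\subsection{The fields $\F$ and $\BB$}
Let $\mathbb H=\{h\ne0\mid\operatorname{Re}h\ge0\}$. Let $\F$ be the field of germs of meromorphic functions along sets $\mathbb H\setminus\Sigma$, where $\Sigma\subset\R$ is closed and discrete. We embed $\C(v)$ into $\F$ by $v=e^{-\pi\ii h/d}$. The involution $\bar f(h)=\overline{f(\bar h)}$ sends $v$ to $v\inv$.

Call $h$ \emph{unitary} if $h\in\ii\R_{>0}$. Then $q>1$, and parallel transport along real paths is unitary for all equations below. Identities over $\F$ can be checked at unitary $h$. \emph{All limits and adjoints are taken at unitary $h$.}

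Let $\E$ be the ring of functions which are holomorphic near $\mathbb H$ and satisfy $|f(h)|\le e^{C|h|}$ for some $C$ and all $h\in\mathbb H$ with $|h|\ge1$. Let $\E_b\subset\E$ consist of those which are bounded for $h\in\ii\R$, $|h|\ge1$. Let $\BB\subset\F$ be the fraction field of $\E_b$.

\begin{lem}\label{lem:carlson}
A subspace of $\F^n$ which is defined over both $\BB$ and $\C(v)$ is defined over $\C$.
\end{lem}

\begin{proof}
By considering the reduced echelon basis, it suffices to show that $\BB\cap\C(v)=\C$. Otherwise there is a relation $\sum_{k=0}^mf_kv^k=0$ with $f_k\in\E_b$ and $f_m\ne0$. Then $f_m(\ii t)=O(e^{-\pi t/d})$ as $t\to+\infty$. So $g=f_m\bar f_m$ is $O(e^{-\pi|t|/d})$ at both ends of the imaginary axis. The Phragm\'en-Lindel\"of principle in the two quadrants gives $|g(h)|\le Ce^{C\operatorname{Re}h-\pi|\operatorname{Im}h|/d}$ for $|h|\ge1$. By Carlson's theorem \cite[\S5.8]{Ti39}, a holomorphic function of exponential type on a closed half-plane which decays exponentially on the boundary is zero. Applied to $g(h+1)$, this is a contradiction.
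\end{proof}

\subsection{Regular singularities}
Consider the equation
\[
s\partial_sY=h\big(H_0+sH_1(s)\big)Y,
\]
with $H_1$ analytic on $[0,1]$. It has a fundamental solution $g(s)s^{hH_0}$ over $\F$, where $g$ is analytic in $s$ and $g(0)=1$. Put $g=g(1)$. Let $W_c$ be the eigenspaces of $H_0$.

\begin{lem}\label{lem:reg}
\begin{enumerate}
\item The subspaces $gW_{\ge c}$ and the isomorphisms $W_c\to gW_{\ge c}/gW_{>c}$ induced by $g$ are defined over $\BB$.
\item If $\pi$ is the projection onto the eigenspace of $H_0$ with the least eigenvalue, then $\pi g\inv$ has entries in $\E$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $c$ is the greatest eigenvalue and $x\in W_c$. Then
\[
g(s)x=x+h\int_0^s(s/r)^{h(H_0-c)}H_1(r)g(r)x\,dr,
\]
and $\|(s/r)^{h(H_0-c)}\|\le1$ for $h\in\mathbb H$. Iteration shows that $gx$ has entries in $\E$. They lie in $\E_b$, because $\|gx\|=\|x\|$ for imaginary $h$. Applying this to the dual equation gives (2).

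For general $c$, let $x_1,\dots,x_k$ be a basis of $W_{>c}$. Apply the first case to the exterior powers of the equation. It shows that $gx_1\wedge\dots\wedge gx_k$ and $gx_1\wedge\dots\wedge gx_k\wedge gx$ have entries in $\E_b$ for $x\in W_c$. This gives (1).
\end{proof}

\subsection{Stokes matrices}
Consider the equation
\begin{equation}\label{eq:irr}
\partial_zY=h\big(-A+N(z)\big)Y,\qquad N(z)=N/z+O(z^{-2})\ \text{ rational}.
\end{equation}
Let $[N]$ be the component of $N$ which commutes with $A$, and $N_+$ the component which raises the eigenvalue of $A$. We recall the classical theory \cite{BJL79,Si90}.

Exclude the real $h$ for which two eigenvalues of $h[N]$ on one eigenspace of $A$ differ by a nonzero integer. Then there is a unique formal solution $(1+O(z\inv))e^{-hzA}z^{h[N]}$. There are unique solutions $Y_\pm$ asymptotic to it in the sectors $|\arg(hz)\mp\pi/2|<\pi$, and they are holomorphic in $h$. We have $\bar Y_+=Y_-=Y_+S$ for large real $z$, where the Stokes matrix $S$ is such that $S-1$ raises the eigenvalue of $A$.

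\begin{lem}\label{lem:type}
Suppose that $[N]$ is scalar on each eigenspace of $A$, and that $N(z)$ has no pole on $[z_0,\infty)$. Then $Y_+(z_0)^{\pm1}$ and $S$ have entries in $\E$.
\end{lem}

\begin{proof}
No $h$ is excluded, and $\det Y_+(z_0)=e^{rh}$ with $r$ real. So we only need to bound $Y_+(z_0)$ for $|h|\ge1$. Let $x$ be a unit vector with $Ax=ax$ and $[N]x=bx$. Fix a large $\varrho$ and work on the line $hz=t+\ii\varrho|h|$, $t\in\R$. The function $y(t)=z^{-hb}e^{hza}Y_+x$ is bounded, tends to $x$ at $+\infty$, and satisfies
\[
y'=(a-A+\beta)y,\qquad\beta=N(z)-b/z .
\]
Put $\ve(t)=1/|z|\le1/\varrho$. Then $\beta=O(\ve)$, and the diagonal block of $\beta$ on $\ker(A-a)$ is $O(\ve^2)$. Write $y=y_0+y_1$ with $y_0\in\ker(A-a)$ and $y_1$ orthogonal to it. There are $C,\sigma>0$, independent of $h$ and $\varrho$, such that
\[
|y_1(t)|\le C\int_\R e^{-\sigma|t-t'|}\ve|y|\,dt',\qquad
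|y_0(t)|\le1+C\int_t^\infty\big(\ve^2|y_0|+\ve|y_1|\big)dt' .
\]
Let $m(t)=\exp(L\int_t^\infty\ve^2)$ and $\mu=\sup|y|/m<\infty$. The derivative of $\log(\ve m)$ is at most $1/\varrho+L/\varrho^2$ in absolute value. If this is at most $\sigma/2$, we get
\[
|y_1|\le C_1\mu\,\ve m,\qquad|y_0|\le1+C_2\mu m/L,
\]
with $C_1,C_2$ independent of $L,\varrho,h$. Choose $L=4C_2$ and then $\varrho\ge4C_1$ large. We obtain $\mu\le2$, so $|y(0)|\le2e^{\pi L|h|/\varrho}$. At $t=0$ we have $|z|=\varrho$. Gronwall's inequality along an arc and a real segment now gives the bound at $z_0$.
\end{proof}

Now let $N(z)=N/z$. Put $Z_+=Y_+$ on $\arg z=0$ and $Z_-=Y_-q^{-[N]}$ on $\arg z=-\pi$. For unitary $h$ these are asymptotic to $e^{-hzA}|z|^{h[N]}$ as $z\to\pm\infty$. The matrices $J_\pm=\lim_{z\to\pm0}|z|^{-hN}Z_\pm$ are unitary, and they are defined over $\F$. The continuation of $Z_-$ through the lower half-plane is $Z_+R$, where
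\begin{equation}\label{eq:R}
R=Sq^{-[N]}=J_+\inv q^{-N}J_- ,\qquad\text{and}\qquad \bar J_+=J_+S,\quad \bar S=S\inv .
\end{equation}
We call $S,R,J_\pm$ the \emph{data of $(A,N)$}. Replacing $A$ by $-A$ exchanges $J_+$ and $J_-$.

Suppose that $A=\diag(A_1,A_2)$ with $A_1>A_2$, and that $N$ has eigenvalues $N_{22}+a$ and $N_{22}-b$. Then \eqref{eq:irr} reduces to Kummer's equation, and
\begin{equation}\label{eq:kummer}
S_{12}=\frac{2\pi\ii\,hN_{12}\,\big(h(A_1-A_2)\big)^{h(a-b)}}{\Gamma(1+ha)\,\Gamma(1-hb)} .
\end{equation}

\subsection{Several variables}
Consider a flat system on the complement of finitely many linear hyperplanes $H=\ker\ell_H\subset\R^n$,
\begin{equation}\label{eq:arr}
dY=h\Big(-dA(z)+\sum_HN_H\,d\log\ell_H\Big)Y .
\end{equation}
Here the $A(z)$ commute and are linear in $z$, and $N_H$ commutes with $A(z)$ for $z\in H$. Let $[N_H]$ be the component of $N_H$ which commutes with all $A(z)$.

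If $Y$ is a solution on a chamber with wall $H$, then $\Res_HY=\lim_{\ell_H\to0}|\ell_H|^{-hN_H}Y$ solves the system on $H$ obtained by omitting $N_H$. The map $\Res_H$ is bijective. It is defined over $\F$ and commutes with the bar.

Call $p\in\R^n$ \emph{admissible} if $N_p=\sum_{H\not\ni p}[N_H]$ commutes with $N_H$ for all $H\ni p$. This is immediate for each vector used below.

\begin{lem}\label{lem:arr}
\begin{enumerate}
\item Let $p$ be admissible, and let $Y$ be a solution on a chamber whose closure contains $p$. Then
\[
(\Lim_pY)(z)=\lim_{s\to+\infty}s^{-hN_p}e^{hsA(p)}Y(z+sp)
\]
solves the system in which only the $H\ni p$ are kept. It equals $G_p(z)Y(z)$, where $G_p(z)\inv$ is the value at $s=0$ of $Y_+$ for the equation in $s$. The map $\Lim_p$ commutes with $\Res_H$ for $H\ni p$.
\item Suppose that the $[N_H]$ commute. Each chamber $\mathcal C$ has a unique solution
\[
Z_{\mathcal C}=\big(1+O(r\inv)\big)\,e^{-hA(z)}\prod_H|\ell_H(z)|^{h[N_H]},
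\]
where $r$ is the distance from $z$ to the walls. The estimate is uniform for $|h|\le1$.
\item Suppose moreover that $\mathcal C,\mathcal C'$ are adjacent along $H$, with $\ell_H>0$ on $\mathcal C$. Suppose that their common open face $\mathcal D$ contains an admissible $p$ such that $c_p=\prod_{H'\ne H}|\ell_{H'}(p)|^{h[N_{H'}]}$ commutes with $N_H$. Let $R,J_\pm$ be the data of $(A(p'),N_H)$, where $\ell_H(p')=1$. Then $Z_{\mathcal C'}$ continues through $\operatorname{Im}\ell_H<0$ to $Z_{\mathcal C}R$, and $\Res_HZ_{\mathcal C}=Z_{\mathcal D}J_+$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $X_H$ with $[A(z),X_H]=\ell_H(z)(N_H-[N_H])$. The substitution $Y=(1+\sum X_H/\ell_H)Y_1$ replaces $N_H$ by $[N_H]$ for each $H$ in the sum, up to an error term.

For (1), sum over $H\not\ni p$. At $z+sp$ the error is $O(s^{-2})$ in the direction $p$ and $O(s\inv)$ in the other directions. The factor $s^{-hN_p}e^{hsA(p)}$ is unitary and commutes with the limiting coefficients. So the limit exists and solves the stated system. The equation in $s$ is analytic in $z$ across any $H\ni p$, and on $H$ it commutes with $N_H$ by flatness. The same is then true of $G_p$, which gives the last claim.

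For (2), sum over all $H$. The error is $O(r^{-2})$. Hence $\prod_H|\ell_H|^{-h[N_H]}e^{hA}Y_1$ converges along each ray parallel to a fixed vector of $\mathcal C$. The limit is the same for all these rays, and it differs from the value at $z$ by $O(r\inv)$.

For (3), comparison of asymptotics shows that $\Lim_pZ_{\mathcal C}$ and $\Lim_pZ_{\mathcal C'}$ are
\[
e^{-hA(z-\ell_H(z)p')}Z_\pm(\ell_H(z))\,c_p .
\]
Since $G_p$ is analytic across $H$ and $c_p$ commutes with $R$ and $J_+$, both claims follow.
\end{proof}

Apply (2) with $n=1$, fix a large $|z|$, and let $h\to0$. This shows that $J_\pm\to1$. The Gauss decomposition $Sq^{-2[N]}S^*=J_+\inv q^{-2N}J_+$ then gives
\begin{equation}\label{eq:small}
J_\pm\to1,\qquad S=1-2N_+\log q+o(h)\qquad(h\to0).
\end{equation}

\section{Stokes matrices and the quantum group}\label{sec:U}

In this section, we construct $\U$ and its integral form from the dynamical KZ system. A \emph{natural operator} is a family of operators over $\F$ on the finite-dimensional $\fg$-modules which commutes with all $\fg$-homomorphisms. Automorphisms of $\fg$ act on natural operators. We say that a natural operator lies in $\widehat U(\mathfrak s)$ if it is given on each module by an element of $U(\mathfrak s)\otimes\F$.

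\subsection{The dynamical KZ system}
Choose real root vectors with $(e_\al,f_\al)=1$ and $e_\al^*=f_\al$, and put $\varkappa_\al=\frac12(e_\al f_\al+f_\al e_\al)$. By \cite{FMTV00}, the following system in $z\in\R^n$ and $A\in\fh_\R$, with values in a tensor product of $n$ modules, is flat:
\begin{equation}\label{eq:KZ}
dY=h\Big(-d\sum_az_aA^{(a)}+\sum_{a<b}\Omega_{ab}\,d\log(z_b-z_a)+\sum_{\al>0}\varkappa_\al\,d\log\al(A)\Big)Y .
\end{equation}
Here $\varkappa_\al$ acts diagonally. For fixed dominant $A$, the equations in $z$ are of the form \eqref{eq:arr}. For $n=2$ they reduce to the pair $(A^{(2)},\Omega)$. We denote its solutions and data by $Z^A_\pm,S^A,R^A,J^A_\pm$.

Fix $A$ such that the $\al_i(A)$ are positive and linearly independent over $\Q$. Let $A_0$ be dominant with centralizer $\fl$, and let $A'$ be the half sum of the positive coroots of $\fl$. Put $\varkappa=\frac12(C_\fl-C_\fh)$. A solution $Y$ at $A$ extends to a solution of \eqref{eq:KZ}, and
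\[
(\mathcal PY)(z)=\lim_{\ve\to+0}\ve^{-h\varkappa}\,Y(z,A_0+\ve A')
\]
is a solution at $A_0$. The map $\mathcal P$ is multiplication by a matrix which is entire in $z$ and commutes with $\Omega_{ab}$ on $z_a=z_b$. So it commutes with $\Res$.

Let $P$ be this matrix for $n=1$ and $z=0$. It is a unitary, bar invariant natural operator which preserves weights and tends to $1$ as $h\to0$. Let $S^\fl,R^\fl,J^\fl_\pm$ be the data of $(A'^{(2)},\Omega_\fl)$.

\begin{lem}\label{lem:levi}
We have $\mathcal PZ^A_\pm=Z_\pm^{A_0}J^\fl_\pm(P\otimes P)$. Hence
\begin{equation}\label{eq:levi}
(P\otimes P)R^A(P\otimes P)\inv=(J_+^\fl)\inv R^{A_0}J_-^\fl ,
\end{equation}
and the component of this operator which commutes with $A_0^{(2)}$ is $R^\fl$.
\end{lem}

\begin{proof}
Take $z_1=0$ and $z_2=z$. For regular dominant $\tilde A$ put
\[
X=\sum_{\al>0}(f_\al\otimes e_\al-e_\al\otimes f_\al)/\al(\tilde A).
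\]
In the equations in $\tilde A$, the substitution $Y=(1+X/z)Y_1$ replaces $\Delta\varkappa_\al$ by $\varkappa_\al^{(1)}+\varkappa_\al^{(2)}$, up to $O(z\inv)$. Letting $z\to\pm\infty$, we see that $Z^A_\pm$ extends to $Z^{\tilde A}_\pm\,(P(\tilde A)\otimes P(\tilde A))$. Here $P(\tilde A)$ is the transport from $A$ to $\tilde A$ for $n=1$, $z=0$.

Now let $\tilde A=A_0+\ve A'$, and keep in $X$ only the roots outside $\fl$. The substitution replaces $\Omega$ by $\Omega_\fl$ in the equation in $z$, with an error $O(z^{-2})$ which is uniform in $\ve$. Hence, uniformly in $\ve$,
\[
Z_\pm^{\tilde A}(z)=\big(1+O(z\inv)\big)\,e^{-hzA_0^{(2)}}Z^\fl_\pm(\ve z)\,\ve^{-h\Omega_\fh}.
\]
As $\ve\to0$ we have $Z^\fl_\pm(\ve z)\sim|\ve z|^{h\Omega_\fl}J^\fl_\pm$ and $P(\tilde A)\sim\ve^{h\varkappa}P$. The operator
\[
\varkappa^{(1)}+\varkappa^{(2)}-\Omega_\fh=\Delta\varkappa-\Omega_\fl=\tfrac12\big(C_\fl^{(1)}+C_\fl^{(2)}-\Delta C_\fh\big)
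\]
commutes with $J^\fl_\pm$ and $\Omega_\fl$. So the powers of $\ve$ cancel, and
\[
\mathcal PZ^A_\pm=\big(1+O(z\inv)\big)e^{-hzA_0^{(2)}}|z|^{h\Omega_\fl}J^\fl_\pm(P\otimes P).
\]
This is the first claim, and the others follow from \eqref{eq:R}.
\end{proof}

Write $S^A=\sum_\beta S_\beta$, where $S_\beta$ raises the weight of the second factor by $\beta$. If $\beta\ne0$ and $S_\beta\ne0$, the lemma gives $\beta(A_0)>0$ for all regular dominant $A_0$. Hence $\beta$ is a sum of simple roots.

\subsection{The action of $\U$}
Let $\omega$ be the involution of $\fg$ with $\omega(f_i)=-e_i$.

\begin{prop}\label{prop:U}
There are natural operators $E_i,F_i$ with the following properties.
\begin{enumerate}
\item They define an action of $\U$, with $V(\la)_\F\cong L(\la)_\F$ by $x_\la\mapsto\eta_\la$. They tend to $e_i,f_i$ as $h\to0$.
\item We have $S^A=\Theta$. The map $J^A_+$ is an isomorphism from the tensor product of the $\U$-modules $V_\F$ and $V'_\F$ to the $\U$-module $(V\otimes V')_\F$.
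\item The bar and the adjoint are given by $\psi$ and $\wp$, and $\omega(F_i)=-E_i$.
\item The divided powers $F_i^{(n)}$ have entries in $\E$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit the superscript $A$. Since $\Delta A$ commutes with the equation, replacing $A$ by $-A$ amounts to exchanging the two factors. Therefore
\begin{equation}\label{eq:sym}
J_-=(J_+)_{21},\qquad R^*=R_{21},\qquad(\omega\otimes\omega)S=S_{21}.
\end{equation}
Apply Lemma~\ref{lem:arr}(3) for $n=3$, using vectors $p$ with entries $0$ and $1$. Move $z_3$ from the left of $z_1<z_2$ to the right, and take $\Res$ at $z_1=z_2$. This gives the first identity below, and the second follows from it by \eqref{eq:R} and \eqref{eq:sym}:
\begin{equation}\label{eq:YB}
R_{(12)3}J_+=J_+R_{23}R_{13},\qquad R_{23}R_{13}R_{12}=R_{12}R_{13}R_{23}.
\end{equation}
Here $J_+$ acts on the first two factors.

(1) Write $x_i=x_{\varpi_i}$. Define $F_i$ and $E_i$ by
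\[
S_{\al_i}(x\otimes f_ix_i)=-\delta_i\,F_ix\otimes x_i,\qquad
S_{\al_i}(x_i\otimes x)=-\delta_i\,f_ix_i\otimes E_ix .
\]
They tend to $f_i,e_i$ by \eqref{eq:small}. Let $x$ be a highest weight vector on which $\al_i^\vee$ acts by $m$. The vectors $f_i^nx\otimes x_i$ and $f_i^{n-1}x\otimes f_ix_i$ span a subspace stable under $\Omega$. Formula \eqref{eq:kummer} applies with $N_{12}=d_i$, $a=d_i(m-n+1)$ and $b=d_in$. It gives
\begin{equation}\label{eq:string}
F_i\,f_i^{n-1}x=\frac{[n]_i}{n}\,\frac{\Gamma(1+hb)}{\Gamma(1+ha)}\,\big(h\al_i(A)\big)^{h(a-b)}f_i^nx .
\end{equation}
In particular $F_ix_i=f_ix_i$ and $E_if_ix_i=x_i$.

In the second identity of \eqref{eq:YB}, move the factors $q^{-\Omega_\fh}$ to the right and cancel them. Take the coefficient of $x_i\mapsto f_ix_i$ in the first factor and of $f_jx_j\mapsto x_j$ in the third. We get
\[
\delta_i\delta_jF_jE_i-\delta_{i,j}\delta_iK_i\inv=\delta_i\delta_jE_iF_j-\delta_{i,j}\delta_iK_i .
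\]
This is the commutation relation of $\U$. The Serre relations follow, as they always do on finite-dimensional weight modules. Comparison of characters gives (1).

(2) Take the coefficient of $f_ix_i\mapsto x_i$ in the third factor of \eqref{eq:YB}. We get $F_iJ_+=J_+\Delta(F_i)$ and
\begin{equation}\label{eq:theta}
\Delta(F_i)\,S=S\,(1\otimes F_i+F_i\otimes K_i).
\end{equation}
A weight preserving map of finite-dimensional modules which commutes with all $F_i$ is a $\U$-homomorphism. Equation \eqref{eq:theta} and the condition $S(x\otimes x_\la)=x\otimes x_\la$ determine $S$ on $V\otimes V(\la)$. Both hold for $\Theta$, so $S=\Theta$.

(3) The operators $E_i,F_i$ are bar invariant because $\bar S=S\inv$. From $R^*=R_{21}$ we get $F_i^*\otimes E_i^*=\wp(F_i)\otimes\wp(E_i)$. Evaluation on $f_ix_i$ then gives $F_i^*=\wp(F_i)$. Likewise $\omega(F_i)$ is a multiple of $E_i$. For $\fg=\mathfrak{sl}_2$ the multiple is $-1$, as one sees on $V(\varpi)$.

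In general apply Lemma~\ref{lem:levi} to the Levi subalgebra with simple root $\al_i$. On each of the lines through $x_i$ and $f_ix_i$, the operator $P$ is of the form $e^{rh}$ with $r$ real. So for some real $r_i$, conjugation by $P$ takes $e^{r_ih}F_i$ and $e^{-r_ih}E_i$ to the operators for this $\mathfrak{sl}_2$. We rescale $F_i,E_i$ by these factors, which affects no other claim. Since $\omega(P)=P$, we now have $\omega(F_i)=-E_i$.

(4) Fix $V$ and $n$. Let $V'$ be the Verma module with highest weight vector $x'$ of weight $m\rho$, where $m$ is real and large. Only finitely many weight spaces of $V'$ are involved, and the contravariant form is positive definite on them. So \eqref{eq:YB}--\eqref{eq:theta} and the commutation relation remain valid there. Thus $S$ acts on $V\otimes F_i^{(n)}x'$ by the quasi-$R$-matrix of $\mathfrak{sl}_2$. The component of $S(x\otimes F_i^{(n)}x')$ in $V\otimes x'$ is therefore
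\[
(-1)^nq_i^{-n(n-1)/2}\prod_{k=0}^{n-1}\big(q_i^{m-k}-q_i^{k-m}\big)\;F_i^{(n)}x\otimes x' .
\]
By \eqref{eq:string} and Stirling's formula, $F_i^{(n)}x'\in\E f_i^nx'$. Since $A$ separates the weights of $V'$, Lemma~\ref{lem:type} applies on each weight space of $V\otimes V'$. Hence $F_i^{(n)}\prod_k\sin(\pi d_i(m-k)h)$ has entries in $\E$. Choose two values of $m$ for which these products have no common zero in $\mathbb H$. This shows that $F_i^{(n)}$ is holomorphic, and the maximum principle gives the growth bound.
\end{proof}

\section{Stokes matrices and the coideal subalgebra}\label{sec:Ui}

In this section, we identify $\Upsilon$ with a Stokes matrix. Fix a dominant $A_0\in\fa$ which separates the restrictions to $\fa$ of the weights of $G$. Its centralizer is $\fl=\fm\oplus\fa$, and $\varkappa=\frac12(C_\fm-C_\ft)$.

\emph{From now on we conjugate the action of $\U$ by $P$}, so that $\eta_\la=Px_\la$. Parts (1) and (3) of Proposition~\ref{prop:U} still hold. The isomorphism in part (2) becomes $\mathbf J=PJ_+^A(P\otimes P)\inv$, and $\bar{\mathbf J}=\mathbf J\Theta$. The operator \eqref{eq:levi} is $\mathbf R=\Theta q^{-\Omega_\fh}$. By Lemma~\ref{lem:levi}, $E_j$ and $F_j$ lie in $\widehat U(\fg_\bullet)$ for $j\in\I_\bullet$. So do both legs of $J^\fl_\pm$.

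\subsection{The involution $\theta$}

\begin{lem}\label{lem:T}
For $i\in\I_\circ$ we have $q^\varkappa\,\theta(F_i)\,q^{-\varkappa}=\epsilon_iq^{-(\rho_\bullet,\al_i)}T_{w_\bullet}(E_{\tau i})$.
\end{lem}

\begin{proof}
The diagram automorphism $\tau$ fixes $A_0$ and $A'$, so it fixes $\mathbf R$. The $\al_i$-component of $\Theta$ is $\delta_iF_i\otimes\omega(F_i)$. Hence $\tau(F_i)=\pm F_{\tau i}$, and the limit $h\to0$ shows that the sign is $+$. It follows that $\omega'(F_i)=\epsilon_iE_{\tau i}$ and $\omega'(E_i)=\epsilon_iF_{\tau i}$ for all $i\in\I$.

Let $j\in\I_\bullet$. Since $\theta$ fixes $E_j$ and $F_j$, conjugation by $n_\bullet$ sends them to $-F_{\tau j}$ and $-E_{\tau j}$. Conjugation by $n'=T_{w_\bullet}K_{-\rho_\bullet}q^{-\varkappa}$ does the same, because $T_{w_\bullet}(E_j)=-F_{\tau j}K_{\tau j}$ and $T_{w_\bullet}(F_j)=-K_{\tau j}\inv E_{\tau j}$. So $n_\bullet=cn'$ on each simple $\fl$-submodule, for some $c\in\F$.

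If this submodule has highest weight $\mu$ and extremal canonical vectors $\eta,\xi$, then $T_{w_\bullet}\eta=\pm q^{(2\rho_\bullet,\mu)}\xi$ and $T_{w_\bullet}\xi=\eta$. Hence $n'^2=\pm1$ on it. Also $n_\bullet^2=\pm1$, so $c^4=1$. Letting $h\to0$ gives $c=1$. Thus $q^\varkappa n_\bullet=T_{w_\bullet}K_{-\rho_\bullet}$, and the lemma follows from $\theta=\Ad(n_\bullet)\omega'$.
\end{proof}

\subsection{The cyclotomic KZ system}
Put $\Omega^\theta=(\theta\otimes1)\Omega=2\Omega_\fk-\Omega$ and $D=C_\fk+2\chi-\frac12C_\fg$. Then
\begin{equation}\label{eq:D}
\Delta D=D^{(1)}+D^{(2)}+\Omega^\theta,\qquad [D]=\tfrac12(C_\fm-C_\fa)+2\chi_0,
\end{equation}
where $[D]$ is the component commuting with $A_0$, and $\chi_0\in\ft$ is the projection of $\chi$ to $\fh$. The element $\chi_0$ is central in $\fm$. Consider
\begin{equation}\label{eq:cyc}
\begin{split}
dY=h\Big(&\sum_a\big(-A_0^{(a)}dz_a+D^{(a)}d\log(2z_a)\big)\\
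&+\sum_{a<b}\big(\Omega_{ab}\,d\log(z_b-z_a)+\Omega^\theta_{ab}\,d\log(z_b+z_a)\big)\Big)Y .
\end{split}
\end{equation}
Without $A_0$ this is the flat cyclotomic KZ system; see \cite{DNTY23}. Since $\theta A_0=-A_0$, each residue commutes with $\sum z_aA_0^{(a)}$ on its hyperplane. So \eqref{eq:cyc} is flat and of the form \eqref{eq:arr}. It commutes with the diagonal action of $\fm$. Let $\mathsf S,\mathsf R$ and $\mathsf J=\mathsf J_+$ be the data of $(A_0/2,D)$.

\begin{prop}\label{prop:Ui}
We have $\mathsf J\,\Ui\mathsf J\inv\subset\widehat U(\fk)$ and $\mathsf S=\Upsilon$.
\end{prop}

\begin{proof}
The operators $\mathsf J$ and $\mathsf S$ commute with $\widehat U(\fm)$, so the main point is to treat $B_i$.

\emph{Step 1.} Take $n=2$. The operators $[D]^{(1)}$, $[D]^{(2)}$ and $\Omega_\fm\pm\Omega_\fa$ commute. Lemma~\ref{lem:arr}(3) applies to the walls in $z_1\ge0$, with $p=(0,\pm1)$, $(\frac12,\pm\frac12)$ and $(1,0)$. On $z_1=0$ the system becomes
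\begin{equation}\label{eq:y}
\partial_{z_2}Y=h\big(-A_0^{(2)}+(D^{(2)}+2\Omega_\fk)/z_2\big)Y .
\end{equation}
Let $\mathsf Z(z_2)$ be its solution $Z_{\mathcal D}$ on $z_2>0$, and $\mathbb S$ its Stokes matrix in this normalization. Their first legs lie in $\widehat U(\fk)$, and $\bar{\mathbb S}=\mathbb S\inv$. Move $z_2$ from $z_2<-z_1$ to the chamber $\mathcal C=\{0<z_1<z_2\}$, and take $\Res$ at $z_1=0$. With subscripts denoting tensor factors, we get
\begin{equation}\label{eq:RKR}
\Res Z_{\mathcal C}=\mathsf Z\,\mathsf J_1,\qquad
\mathsf J_1\inv\,\mathbb S\,q^{-[D]^{(2)}-2\Omega_\fm}\,\mathsf J_1=R^{A_0}\,\mathsf R_2\,\theta_1(R^{A_0}).
\end{equation}
The right-hand side is an analytic form of the tensor $K$-matrix of \cite{Ko20}. Put
\[
\mathbb X=(\mathsf J_1J^\fl_+)\inv\,\mathbb S\,\mathsf J_1J^\fl_+ .
\]
Its first leg lies in $\mathsf J\inv\widehat U(\fk)\mathsf J$. By \eqref{eq:R},
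\begin{equation}\label{eq:barX}
\bar{\mathbb X}=(\mathsf S_1S^\fl)\inv\,\mathbb X\inv\,\mathsf S_1S^\fl .
\end{equation}

\emph{Step 2.} Let $\phi=\Ad(q^{C_\fm/2})\circ\theta$ and $\mathsf R'=\mathsf Rq^{C_\fm/2}=\mathsf Sq^{C_\fa/2}K_{-2\chi_0}$. Since $\theta_1(R^{A_0})$ commutes with $\Delta C_\fm$, we have
\[
R^{A_0}\,\mathsf R_2\,\theta_1(R^{A_0})\,q^{(\Delta C_\fm-C_\fm^{(1)})/2}=R^{A_0}\,q^{\Omega_\fm}\,\mathsf R'_2\,\phi_1(R^{A_0}).
\]
Substitute $R^{A_0}=J^\fl_+\mathbf R(J^\fl_-)\inv$ and $q^{-\Omega_\fm}=J^\fl_+S^\fl q^{-\Omega_\ft}(J^\fl_-)\inv$. The operators $J^\fl_\pm$ are fixed by $\phi_1$ and commute with $\mathsf R'_2$. It follows that
\begin{equation}\label{eq:three}
\big(\mathbf R\,q^{\Omega_\ft}(S^\fl)\inv\big)\cdot\mathsf R'_2\cdot\phi_1(\mathbf R)=\mathbb X\cdot(\text{an operator commuting with }A_0^{(2)}).
\end{equation}

Let $i\in\I_\circ$, $\al=\al_i$ and $\varpi=\varpi_i$. Take $V(\varpi)$ as the second factor. The span of $\eta_\varpi$ and $F_i\eta_\varpi$ is stable under the three factors on the left of \eqref{eq:three}, and $S^\fl$ is trivial on it. Write $\mathsf u(x)=\left(\begin{smallmatrix}1&-\delta_ix\\0&1\end{smallmatrix}\right)$. In this basis the three factors are
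\[
\mathsf u(F_i)\diag(K_{-\varpi_\fa},K_{\al_\fa-\varpi_\fa}),\qquad
\mathsf u(s_i)\diag(a,a'),\qquad
\mathsf u(\phi F_i)\cdot(\text{diagonal}).
\]
Here $s_i\in\F$ and $a/a'=q^{(\varpi_\fa,\al)-|\al_\fa|^2/2-2(\chi,\al)}$. By Lemma~\ref{lem:T},
\[
\phi F_i=\epsilon_i\,q^{|\al_\ft|^2/2-(\rho_\bullet,\al)}\,T_{w_\bullet}(E_{\tau i})K_{-\al_\ft},
\]
which has weight $\al_\fa-\al_\ft$. Multiply out and use $(\al,\theta\al)=|\al_\ft|^2-|\al_\fa|^2$. We find that $\mathbb X$ acts by
\begin{equation}\label{eq:B}
\mathsf u\big(F_i+\varsigma_iT_{w_\bullet}(E_{\tau i})K_i\inv+s_iK_{-\al_\fa}\big),
\end{equation}
with $\varsigma_i$ as in \eqref{eq:par}.

\emph{Step 3.} We show that $s_i=\kappa_i$. Since $\mathsf S$ commutes with $\ft$, both vanish unless $\theta\al=-\al$. Assume that $\theta\al=-\al$, so $\varsigma_i=q_i\inv$. The automorphism of $\fg$ which changes the signs of $e_i,f_i$ and fixes the other generators commutes with $\theta$. If $\chi=0$ it fixes $\mathsf S$, so $s_i=0$.

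Next suppose that $(\chi,\cdot)$ comes from a character of $K$. Choose a vector $x\ne0$ in a finite-dimensional $\fg$-module on which $\fk$ acts by this character. On $x\otimes V(\varpi)$, equation \eqref{eq:y} for the parameter $0$ is the one-point equation for the parameter $\chi$, and $J^\fl_+=1$. By \eqref{eq:B} for the parameter $0$, the vector $\mathsf J\inv x$ (also for the parameter $0$) is an eigenvector of $F_i+q_i\inv E_iK_i\inv$ with eigenvalue $s_i$. The eigenvalues of this element are of the form $[k]_i$ with $k\in\Z$, by \cite{Kw93}. Letting $h\to0$ gives $k=(\chi,e_i+f_i)$.

Finally replace such a $\chi$ by $r\chi$, with $r\in\Q$. In the variable $hz$, the Stokes matrix depends holomorphically on $hD$ when $hD$ is small. As $(\chi,\al)=0$, we get $s_i=c(h)\sigma(h,rh)$, where $c\ne0$ is independent of $r$ and $\sigma$ is holomorphic near $(0,0)$. We know that $s_i=[rk]_i$ for $r\in\Z$. If $k=0$, then $\sigma$ vanishes on infinitely many lines through the origin, so $\sigma=0$. If $k\ne0$, the same applies to $\sigma(h,t)\sin(\pi d_ikh)-\sigma(h,h)\sin(\pi d_ikt)$. Hence $s_i=[rk]_i$ for all $r$.

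\emph{Step 4.} Thus \eqref{eq:B} is $\mathsf u(B_i)$, which proves the first claim. Now \eqref{eq:barX} gives $B_i\mathsf S=\mathsf S\psi(B_i)$. So $\mathsf S\psi$ and $\Upsilon\psi$ intertwine the generators of $\Ui$ in the same way, and both fix $\eta_\la$. Since $L(\la)=\Ui\eta_\la$, they coincide.
\end{proof}

\subsection{Isotypic components}
Let $M$ be a tensor module. Iterating $\mathbf J$ from left to right and then applying $\mathsf J$, we obtain a unitary map
\[
\Phi_M:M_\F\longrightarrow\uM_\F .
\]
As $h\to0$, it tends to the specialization at $v=1$. It carries the image of $\Ui\otimes\F$ into that of $U(\fk)\otimes\F$. Since $\Ui$ specializes to $U(\fk)$, a comparison of dimensions shows that the two images correspond exactly. The same holds for finite direct sums of tensor modules.

Hence $M$ is semisimple over $\Ui$, the algebra $\End_{\Ui}M$ is closed under adjoints, and
\begin{equation}\label{eq:hom}
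\Hom_{\Ui}(M,M')_\F=\Phi_{M'}\inv\Hom_\fk(\uM,\uM')_\F\,\Phi_M .
\end{equation}
Let $\pi_\nu$ be the projector of $M_\F$ which corresponds to the $V_K(\nu)$-isotypic projector of $\uM$. It is self-adjoint and tends to the latter as $h\to0$. Put $\pi_c=\sum_{|\hat\nu|^2=c}\pi_\nu$.

\begin{lem}\label{lem:proj}
The projectors $\pi_c$ are defined over $\Q(v)$. For each $b\in\Bi(M)$ there is a number $c(b)$ such that $\pi_cb\equiv\delta_{c,c(b)}\,b$ for all $c$.
\end{lem}

\begin{proof}
By \eqref{eq:R} and Proposition~\ref{prop:Ui}, $\Upsilon q^{-2[D]}\Upsilon^*=\mathsf J\inv q^{-2D}\mathsf J$. The element $C_\fk+2\chi$ acts on $V_K(\nu)$ by $|\hat\nu|^2-c_0$, where $c_0=|\rho_\fk+\chi|^2$. So on $M$ we have
\[
\Upsilon\,q^{-2[D]}\,\Upsilon^*q^{-C_\fg}=\sum_cq^{-2(c-c_0)}\pi_c .
\]
Here $q^{-2[D]}$ and $q^{-C_\fg}$ act by powers of $v$ on the isotypic components for the Levi subalgebra of $\U$ attached to $\I_\bullet$, and for $\U$, respectively.

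The Gram matrix of any part of the canonical basis is invertible over $\Z[[v\inv]]$. By Lusztig's filtration \cite[Proposition 27.1.8]{L94}, the projectors onto these isotypic components therefore have entries in $\Z[[v\inv]]$. Thus the left-hand side has entries in $\Q(v)\cap\Z((v\inv))$. The differences of its eigenvalues are units of this ring, so $\pi_c$ has entries in it too.

Being self-adjoint idempotents, the $\pi_c$ are regular at $v=\infty$. Their values there are orthogonal projections with integer entries. Such a matrix is diagonal with entries $0$ and $1$.
\end{proof}

\section{The $\imath$-canonical bases and isotypic filtrations}\label{sec:main}

In this section, we prove the two main theorems.

\subsection{The $\imath$-canonical basis as a basis of solutions}
Let $M$ have $n$ factors. Define solutions $Z_n$ of \eqref{eq:KZ} at $A$, on $z_1<\dots<z_n$, by
\[
Z_1=e^{-hz_1A},\qquad \Lim_{(0,\dots,0,1)}Z_n=Z_{n-1}\otimes e^{-hz_nA}.
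\]
The vector $p=(\frac12,\dots,\frac12)$ is admissible for \eqref{eq:cyc}, because $N_p$ is $[D]$ acting diagonally. The map $\Lim_p$ identifies the solutions of \eqref{eq:cyc} on $0<z_1<\dots<z_n$ with those of \eqref{eq:KZ} at $A_0$. Put
\[
\Psi_n=\Lim_p\inv(\mathcal PZ_n)\,(P\inv)^{\otimes n}.
\]
This is a unitary map from $M_\F$ to the solutions of \eqref{eq:cyc}. The solution $\Psi_1$ is $Z_+$ for the pair $(A_0/2,D)$, in the variable $2z_1$. Lemma~\ref{lem:levi} and the compatibility of $\Lim$ and $\mathcal P$ with $\Res$ give
\begin{equation}\label{eq:fuse}
\Psi_2=Z_{\mathcal C}J^\fl_+,\qquad \Res_{z_1=z_2}\Psi_n=\Psi_{n-1}(\mathbf J\otimes1).
\end{equation}
In the last formula the first two factors are regarded as one $\fg$-module.

Let $\pr$ be the orthogonal projection onto the highest weight vectors for $\fg_\bullet$. It commutes with all $\fg_\bullet$-homomorphisms, and in particular with the coefficients of \eqref{eq:cyc}.

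\begin{prop}\label{prop:bounded}
For $b\in\Bi(M)$ and fixed $0<z_1<\dots<z_n$, the vector $\pr\Psi_n(z)b$ has entries in $\E_b$.
\end{prop}

\begin{proof}
We have
\[
\pr\Psi_nb=G_p\inv\cdot\pr\mathcal P\cdot Z_n\cdot(P\inv)^{\otimes n}b .
\]
The last factor has entries in $\E$, by Proposition~\ref{prop:U}(4) and the integrality of $b$. So does $Z_n$, by $n-1$ applications of Lemma~\ref{lem:type} on weight spaces.

On a weight space, $\varkappa$ is a scalar plus $\sum f_\al e_\al$, summed over the positive roots of $\fg_\bullet$. So $\pr$ is either zero or the projection for the least eigenvalue of $\varkappa$. By Lemma~\ref{lem:reg}(2) and Gronwall's inequality, $\pr\mathcal P$ has entries in $\E$.

Finally consider the $\fg_\bullet$-highest vectors of a fixed $\ft$-weight. By \eqref{eq:D} and the choice of $A_0$, the operator $[D]$ is scalar on each eigenspace of $A_0$ in this space. So Lemma~\ref{lem:type} applies to $G_p\inv$ there. Altogether $\pr\Psi_nb$ has entries in $\E$.

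For unitary $h$ we have $\|\Psi_nb\|^2=(b,b)\in1+v\inv\Z[v\inv]$, which is bounded. We have $\bar\Psi_1=\Psi_1\Upsilon$ by Proposition~\ref{prop:Ui}. Since $\bar{\mathbf J}=\mathbf J\Theta$, induction using \eqref{eq:fuse} gives $\overline{\Psi_nb}=\Psi_n\psi_\imath(b)=\Psi_nb$. So $\pr\Psi_nb$ is bounded on the lower imaginary half-axis as well.
\end{proof}

Put $M_{\ge c}=\sum_{c'\ge c}\pi_{c'}M$ and $M_c=M_{\ge c}/M_{>c}$. A linear map between based spaces is called \emph{constant} if its matrix has entries in $\C$.

\begin{prop}\label{prop:coarse}
\begin{enumerate}
\item The submodule $M_{\ge c}$ is spanned by the $b\in\Bi(M)$ with $c(b)\ge c$.
\item For tensor modules $M$ and $M'$, the space $\Hom_{\Ui}(M_c,M'_c)$ is spanned by constant maps.
\end{enumerate}
\end{prop}

\begin{proof}
Add a factor $L(\La)$, with $\La$ large. Fix $0<z_1<\dots<z_n<1$, and restrict \eqref{eq:cyc} to the points $(sz_1,\dots,sz_n,1)$. We obtain an equation as in Lemma~\ref{lem:reg}, in which $H_0$ is $C_\fk+2\chi$ acting on $\uM$, plus a scalar. Let $g$ be as in that lemma, and index the eigenspaces $W_c$ by $c=|\hat\nu|^2$.

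We claim that there is a $\fk$-automorphism $a$ of $\uM_\F$ such that
\begin{equation}\label{eq:origin}
g\inv\Psi_{n+1}(z,1)=\lim_{s\to0}s^{-hH_0}\Psi_{n+1}(sz,1)=\mathsf Z(1)J^\fl_+\,(a\Phi_M\otimes1).
\end{equation}
For $n=1$ this follows from \eqref{eq:RKR} and \eqref{eq:fuse}. In general the limit, as a function of $z$, solves the $n$-point system \eqref{eq:cyc} with $A_0$ omitted. The coefficients of that system lie in $\End_\fk\uM$. So applying $\Res_{z_1=z_2}$ changes the limit only by a $\fk$-automorphism of $\uM$. In the coordinates $s$ and $z_2-z_1$ the system has logarithmic poles with normal crossings, so $\Res_{z_1=z_2}$ commutes with the limit $s\to0$. The claim follows from \eqref{eq:fuse} by induction.

Define $j:\uM_\F\to(\uM\otimes V(\La))_\F$ by
\[
j(x)=\pr\mathsf Z(1)J^\fl_+(x\otimes\eta_\La)=\mathsf Z(1)\pr J^\fl_+(x\otimes\eta_\La).
\]
It commutes with $\fk$-homomorphisms in the first factor. We show that it is injective. Letting $h\to0$, it suffices to treat $x\mapsto\pr(x\otimes x_\La)$. The kernel of this map is $\sum_{k\in\I_\bullet}f_k^{(\La,\al_k^\vee)+1}\uM$, which is zero for large $\La$.

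Put $\iota(m)=\pr\Psi_{n+1}(z,1)(m\otimes\eta_\La)$. By \eqref{eq:ext} and Proposition~\ref{prop:bounded}, $\iota$ is defined over $\BB$ with respect to $\Bi(M)$. By \eqref{eq:origin}, $\iota=g\circ j\circ a\Phi_M$. Therefore
\[
(M_{\ge c})_\F=\iota\inv(gW_{\ge c}).
\]
This subspace is defined over $\BB$ by Lemma~\ref{lem:reg}, and over $\C(v)$ by Lemma~\ref{lem:proj}. By Lemma~\ref{lem:carlson} it is defined over $\C$. So it is determined by its limit at $v=\infty$, and (1) follows from Lemma~\ref{lem:proj}.

By Lemma~\ref{lem:reg}(1), the injection $j_c:(M_c)_\F\to(W_c)_\F$ induced by $g\inv\iota=j\circ a\Phi_M$ is defined over $\BB$. Use the same $\La$ for $M'$. By \eqref{eq:hom}, the space $\Hom_{\Ui}(M_c,M'_c)_\F$ is spanned by the maps $\tilde\varphi$ induced by $(a'\Phi_{M'})\inv\varphi\,a\Phi_M$, where $\varphi\in\Hom_\fk(\uM,\uM')$. We have $j'_c\tilde\varphi=(\varphi\otimes1)j_c$, so $\tilde\varphi$ is defined over $\BB$. Lemma~\ref{lem:carlson} now gives (2).
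\end{proof}

The constant endomorphisms of $M_c$ form a semisimple $\C$-algebra, which spans $\End_{\Ui}M_c$. Hence each $\pi_\nu$ is defined over $\C(v)$, and $\pi_\nu M$ is a multiple of an absolutely simple $\Ui$-module $L^\imath(\nu)$. By \eqref{eq:hom}, this module is independent of $M$ and has the same dimension as $V_K(\nu)$. Every $\nu\in\widehat K$ occurs for some $M$.

\subsection{The filtration by $\Gamma$}
The centralizer of $\ft_K$ is a Cartan subalgebra of $\fg$. For each $\nu\in\widehat K$ it has a $\theta$-stable positive system which is compatible with that of $\fk$ and makes $\hat\nu$ dominant: perturb $\hat\nu$ inside $\ft_K$ to a regular element. We call such a system \emph{adapted} to $\nu$. The diagram involution induced by $\theta$ is $\sigma=-w_0\tau$, and it fixes each element of $\Gamma$.

\begin{lem}\label{lem:cartan}
Let $\La$ be dominant and $\sigma$-invariant. Let $\La'$ be the highest weight of $V(\La)$ for a system adapted to $\nu$.
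\begin{enumerate}
\item If $L^\imath(\nu')$ occurs in $L^\imath(\nu)\otimes L(\La)$, then $|\hat\nu'|\le|\nu^++\La|$.
\item We have $(\nu+\La')^+=\nu^++\La$, and $\pi_{\nu+\La'}(m\otimes\xi_\La)\ne0$ for all nonzero $m\in\pi_\nu M$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Ui$ is a right coideal, $\pi_\nu\otimes1$ is a $\Ui$-endomorphism of $M\otimes L(\La)$. So $\pi_{\nu'}(\pi_\nu\otimes1)$ is an idempotent, whose rank is that of its classical limit. Injectivity is an open condition. Hence it suffices to prove both claims for $\fk$-modules.

In (1) we have $\nu'=\nu+\mu|_{\ft_K}$ for a weight $\mu$ of $V(\La)$. Therefore $|\hat\nu'|\le|\hat\nu+\mu|\le|\nu^++\La|$.

In (2), $\La'$ is fixed by $\theta$ and is dominant for the same system as $\hat\nu$. This gives the first claim. The weight vector of weight $\La'$ generates a summand $V_K(\La')$ of $V(\La)$. By the Iwasawa decomposition, the lowest weight vector for $\fh$ generates $V(\La)$ over $\fk$. So its projection to this summand is nonzero. Finally, the Cartan projection $V_K(\nu)\otimes V_K(\La')\to V_K(\nu+\La')$ kills no nonzero pure tensor. Indeed, it is multiplication of sections of line bundles on the flag variety of $K$.
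\end{proof}

For $\Xi\subset\Gamma$ put $M[\Xi]=\sum_{\nu^+\in\Xi}\pi_\nu M$. We can now prove the first main theorem.

\begin{thm}\label{thm:filt}
Let $M$ be a tensor module. There is a unique map $\gamma:\Bi(M)\to\Gamma$ such that, for every upward closed $\Xi\subset\Gamma$, the submodule $M[\Xi]$ is spanned by $\{b\in\Bi(M)\mid\gamma(b)\in\Xi\}$.
\end{thm}

\begin{proof}
Let $b\in\Bi(M)$. Choose $\nu$ with $\pi_\nu b\not\equiv0$, and let $\nu'$ satisfy $\pi_{\nu'}b^*\ne0$. We show that $\nu'^+\le\nu^+$.

Let $\La$ be dominant and $\sigma$-invariant. Put $b_1=b\diamond\xi_\La$ and $c=c(b_1)$. We have
\[
(\pi_\nu\otimes1)\pi_cb_1\equiv\pi_\nu b\otimes\xi_\La\not\equiv0 .
\]
So Lemma~\ref{lem:cartan}(1) gives $c\le|\nu^++\La|^2$. By \eqref{eq:ext} and Proposition~\ref{prop:coarse}(1), the vector $b_1^*=b^*\otimes\xi_\La$ is killed by $\pi_{c'}$ for all $c'>c$. The same is then true of $\pi_{\nu'}b^*\otimes\xi_\La$. With Lemma~\ref{lem:cartan}(2) we obtain
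\begin{equation}\label{eq:ineq}
|\nu'^++\La|^2\le c(b\diamond\xi_\La)\le|\nu^++\La|^2 .
\end{equation}
Take $\La=k(\varpi_i+\sigma\varpi_i)$ and let $k\to\infty$. This gives $(\nu^+-\nu'^+,\varpi_i)\ge0$ for all $i$, that is, $\nu'^+\le\nu^+$.

Since $b^*\equiv b$, it follows that $\gamma(b)=\nu^+$ is independent of the choice of $\nu$. We have also shown that $b^*\in M[\le\gamma(b)]$. If $\gamma(b)\notin\Xi$, then $b^*$ is therefore orthogonal to $M[\Xi]$. So $M[\Xi]$ lies in the span of the $b$ with $\gamma(b)\in\Xi$. The projector onto $M[\Xi]$ becomes the projector onto this span at $v=\infty$, so the dimensions agree. Uniqueness is clear.
\end{proof}

\subsection{The layers}
Put $M[\gamma]=M[\ge\gamma]/M[>\gamma]$. It has the basis $\{b\mid\gamma(b)=\gamma\}$. A submodule is \emph{based} if it is spanned by a part of the basis. Two basis elements lie in the same \emph{cell} if they belong to the same based submodules. Here is the second main theorem.

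\begin{thm}\label{thm:rigid}
Let $M$ and $M'$ be tensor modules, and let $\gamma\in\Gamma$.
\begin{enumerate}
\item The space $\Hom_{\Ui}(M[\gamma],M'[\gamma])$ is spanned by constant maps.
\item Every based submodule of $M[\gamma]$ has a based complement. Thus $M[\gamma]$ is the direct sum of the spans of its cells.
\item Each $L^\imath(\nu)$ has a $\C$-form $L^\imath(\nu)_0$, unique up to a scalar in $\C(v)$, with the following property. For every $M$ there is an isomorphism
\[
M[\gamma]\cong\bigoplus_{\nu^+=\gamma}L^\imath(\nu)^{\oplus[\uM:V_K(\nu)]}
\]
which carries the $\C$-span of the basis onto the sum of the forms $L^\imath(\nu)_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Distinct elements of $\Gamma$ of equal length are incomparable. So $M_c$ is the based direct sum of the $M[\gamma]$ with $|\gamma|^2=c$, and (1) follows from Proposition~\ref{prop:coarse}(2).

Let $\mathcal J$ be the $\C$-algebra of constant endomorphisms of $M[\gamma]$. Identify $M[\gamma]$ with the summand $\sum_{\nu^+=\gamma}\pi_\nu M$ of $M$. Its basis is then orthonormal at $v=\infty$. The adjoint of $\varphi\in\mathcal J$ lies in $\C(v)\mathcal J$, and its value at $v=\infty$ is the conjugate transpose of $\varphi$. So $\mathcal J$ is closed under conjugate transposition.

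Let $N$ be a based submodule. The elements of $\mathcal J$ with image in $N$ form a right ideal, which is therefore generated by an orthogonal projection $e\in\mathcal J$. By (1), this ideal spans all homomorphisms $M[\gamma]\to N$. By semisimplicity the image of $e$ is $N$. Hence $\ker e$ is spanned by the remaining basis elements, which proves (2).

For (3), write $1\in\mathcal J$ as a sum of orthogonal primitive idempotents. This decomposes $M[\gamma]$, together with the $\C$-span of its basis, into simple modules with $\C$-forms. By (1), two isomorphic summands obtained in this way, from any $M$ and $M'$, are related by an isomorphism which preserves the forms. Uniqueness follows from (1) and Schur's lemma.
\end{proof}

\begin{rem}
Put $\Delta^\imath(\nu)=\C[v,v\inv]L^\imath(\nu)_0$. The $\C[v,v\inv]$-form of every tensor module has a filtration with subquotients $\Delta^\imath(\nu)$, and the multiplicities are those of the classical branching from $G$ to $K$. This filtration specializes to every $v\in\C^\times$, including roots of unity. It is a quantum counterpart of the good filtration theorem for symmetric subgroups, conjectured by Brundan and completed by van der Kallen \cite{vdK01}.
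\end{rem}

The next result shows that the filtration cannot be refined in general.

\begin{prop}\label{prop:sharp}
Suppose that $G$ and $K$ have equal rank, and that $\gamma\in\Gamma$ is a regular weight of $G$. Then $\mathcal F=\{\nu\mid\nu^+=\gamma\}$ has $|W_G|/|W_K|$ elements. There is no proper nonempty subset of $\mathcal F$ whose isotypic components span a based submodule of $M[\gamma]$ for every $M$.
\end{prop}

\begin{proof}
The element $\rho_\fk+\chi$ is a weight of $G$, so the $\hat\nu$ are exactly the weights of $G$ which are strictly dominant for $K$. Thus $\mathcal F$ has one element for each Weyl chamber of $G$ inside the dominant chamber of $K$. Any two such chambers are joined by a chain of adjacent ones. So it suffices to find a cell whose span contains $L^\imath(\nu_1)$ and $L^\imath(\nu_2)$, when $\nu_1,\nu_2\in\mathcal F$ belong to adjacent chambers.

Suppose that the common wall has type $i$. Let $\La=(\gamma,\al_i^\vee)\varpi_i$, and let $\La_1,\La_2$ be its conjugates in the two chambers. The weight $\hat\nu_1-\La_1=\hat\nu_2-\La_2$ lies on this wall only, so it equals $\hat\nu$ for some $\nu\in\widehat K$. Choose $M$ and $b\in\Bi(M)$ with $\pi_\nu b\not\equiv0$, and put $b_1=b\diamond\xi_\La$. By Lemma~\ref{lem:cartan}(2), $\pi_{\nu_1}b_1^*$ and $\pi_{\nu_2}b_1^*$ are nonzero. Hence $\gamma\le\gamma(b_1)$, and \eqref{eq:ineq} forces equality. As a functional on the layer, $b_1^*$ vanishes on all cells except that of $b_1$. So both modules occur in the span of this cell.
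\end{proof}

\begin{example}
Let $\fg=\mathfrak{sl}_2$ and $\kappa=[s]$. On the natural representation, $B$ has the eigenvectors $F\eta\pm q^{\mp s}\eta$, with eigenvalues $[s\pm1]$ and labels $|s\pm1|\varpi$. The $\imath$-canonical basis consists of $\eta$ and
\[
F\eta+q^{-s}\eta\ \ (s>0),\qquad F\eta\ \ (s=0),\qquad F\eta-q^{s}\eta\ \ (s<0).
\]
For $s\ne0$ the second element is the eigenvector with the larger label. For $s=0$ the labels agree and there is one cell. This explains the three cases in the rank one example of \cite[\S3.4]{BWW18}.
\end{example}

\begin{example}
Let $(\fg,\fk)$ be $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $(\mathfrak{so}_{2n},\mathfrak{so}_{2n-1})$ or $(E_6,F_4)$. The dominant chamber of $K$ lies in a single chamber of $G$, so $\nu\mapsto\nu^+$ is injective and all layers are isotypic. Each $\nu$ is the restriction of a dominant weight $\la$ of $G$. It occurs once in $V(\la)$ and has the greatest label there. Hence every $L^\imath(\nu)$ is a based submodule of some $L(\la)$.
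\end{example}

\section{The refined Peter-Weyl theorem}\label{sec:PW}

In this section, we assume that the parameters \eqref{eq:par} lie in $\Z[q,q\inv]$. Let $\Ud=\bigoplus_\zeta\Ud1_\zeta$ be the modified form of $\Ui$, and $\Bd$ its $\imath$-canonical basis \cite{BW18b}. Here $\zeta$ runs over the characters of $(\exp\fh)^\theta\subset K$. This group commutes with $\Phi_M$, so $\Ud$ and $\Ui$ have the same image on any finite direct sum of tensor modules. In particular the $L^\imath(\nu)$ are $\Ud$-modules.

Let $\eta_{w_\bullet\la}\in L(\la)$ be the canonical basis element of weight $w_\bullet\la$. Put $m_{\la,\mu}=\eta_{w_\bullet\la}\otimes\eta_\mu\in L(\la)\otimes L(\mu)$. We use two known facts.
\begin{enumerate}
\item[(a)] Given a finite subset of $\Bd\cap\Ud1_\zeta$, the map $u\mapsto um_{\la,\mu}$ sends it injectively into $\Bi(L(\la)\otimes L(\mu))$, whenever $\la,\mu$ are sufficiently dominant and $m_{\la,\mu}$ has weight $\zeta$. This is \cite[Theorem~G]{BW18b}.
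\item[(b)] Let $x$ be a vector of weight $\zeta$ in a finite-dimensional weight $\U$-module. There are arbitrarily dominant $\la,\mu$ and a $\Ud$-homomorphism $\Ud m_{\la,\mu}\to\Ud x$ with $m_{\la,\mu}\mapsto x$. One pair $(\la,\mu)$ exists by the integrability theorem of \cite{Wa24}. It can be replaced by $(\la+\tau\la',\mu+\la')$ for any dominant $\la'$, by the projective system of \cite{BW18b}.
\end{enumerate}

For an upward closed $\Xi\subset\Gamma$, let $\Ud[\Xi]$ be the ideal of elements which kill $L^\imath(\nu)$ whenever $\nu^+\notin\Xi$. Put $\Ud[\gamma]=\Ud[\ge\gamma]/\Ud[>\gamma]$.

\begin{thm}\label{thm:PW}
There is a partition $\Bd=\bigsqcup_{\gamma\in\Gamma}\Bd[\gamma]$ with the following properties.
\begin{enumerate}
\item The ideal $\Ud[\Xi]$ is spanned by $\bigsqcup_{\gamma\in\Xi}\Bd[\gamma]$.
\item The set $\Bd[\gamma]$ maps to a basis of $\Ud[\gamma]\cong\prod_{\nu^+=\gamma}\End L^\imath(\nu)$. It is a union of two-sided cells, and it has $\sum_{\nu^+=\gamma}(\dim V_K(\nu))^2$ elements.
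\item As a left module, $\Ud[\gamma]$ is the direct sum of the spans of its left cells. The matrices of left multiplication on $\Ud[\gamma]$ commute with those of right multiplication, even after $v$ is replaced in the latter by an independent indeterminate.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Sigma\subset\Gamma$ be finite and downward closed, and put $I_\Sigma=\Ud[\Gamma\setminus\Sigma]$. By the density theorem,
\begin{equation}\label{eq:dens}
\Ud/I_\Sigma\cong\prod_{\nu^+\in\Sigma}\End L^\imath(\nu).
\end{equation}
Fix $\zeta$. Let $x$ be the tuple formed by bases of the spaces $1_\zeta L^\imath(\nu)$ with $\nu^+\in\Sigma$, regarded as one vector in a direct sum. Choose $\la,\mu$ as in (b), and put $M=L(\la)\otimes L(\mu)$. For $u\in\Ud1_\zeta$ we have
\begin{equation}\label{eq:test}
u\in I_\Sigma\iff um_{\la,\mu}\in M[\Gamma\setminus\Sigma].
\end{equation}
The forward implication is clear. For the converse, the homomorphism in (b) kills the part of $\Ud m_{\la,\mu}$ in $M[\Gamma\setminus\Sigma]$, so $ux=0$.

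Given $u\in I_\Sigma1_\zeta$, take $\la,\mu$ so large that (a) applies to the basis elements occurring in $u$. By Theorem~\ref{thm:filt} and \eqref{eq:test}, all of them lie in $I_\Sigma$. So $I_\Sigma$ is spanned by a part of $\Bd$.

Put $\Bd_\Sigma=\Bd\setminus I_\Sigma$. By \eqref{eq:dens}, the assignment $\Sigma\mapsto\Bd_\Sigma$ preserves unions and intersections. By (a), these sets exhaust $\Bd$. Hence the sets $\Bd[\gamma]=\Bd_{\le\gamma}\setminus\Bd_{<\gamma}$ partition $\Bd$, and (1) and (2) follow.

For large $\la,\mu$, (a) and \eqref{eq:test} identify $\Ud[\gamma]1_\zeta$ with a based submodule of $M[\gamma]$. By Theorem~\ref{thm:rigid}, it is a based direct summand and a direct sum of cells. The same theorem shows that the endomorphisms of the left module $\Ud[\gamma]$ are spanned by constant maps. Each right multiplication is thus a $\C(v)$-combination of constant matrices which commute with all left multiplications. This proves (3).
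\end{proof}

\end{document}
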